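\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt,topsep=4pt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Ca}{\mathcal C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dA}{\,\mathrm dA}
\newcommand{\db}{\bar\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\mean}[1]{\mathcal M_r[#1]}
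\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\ }

\begin{document}
\title[Functions with large deficiency sum]{Meromorphic functions of finite order with large deficiency sum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine, up to absolute constant factors, how close to $2$ the deficiency
sum of a meromorphic function of given order $\rho\ge1$ can be. If $d$ is the
distance from $2\rho$ to the nearest integer, then
\[
 2-\sup_f\sum_a\delta(a,f)\asymp\frac{d}{\rho\,(1+d^2\log\rho)^{1/4}}.
\]
The least possible value of $\limsup N_1(r,f)/T(r,f)$ has the same size.
In particular, the conjecture of Drasin and Weitsman on the maximal deficiency
sum, which predicts the size $d/\rho$, is false for a set of orders of density one.
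\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Our notation for meromorphic functions in the plane follows \cite{Hay64}.
Thus $T(r,f)$ is the characteristic, $\lambda(f)\le\rho(f)$ are the lower order
and the order, $\delta(a,f)$ is the deficiency of the value $a$, and $N_1(r,f)$
counts the critical points. Put
\[
 \kappa(f)=\limsup_{r\to\infty}\frac{N_1(r,f)}{T(r,f)}.
\]
If $f$ is transcendental and has finite order, the Second Fundamental Theorem gives
\begin{equation}\label{eq:defect}
 \sum_a\delta(a,f)+\kappa(f)\le2.
\end{equation}

The deficiency sum can be equal to $2$. The simplest example is $\exp z^n$, and
F.~Nevanlinna \cite{Nev30} found examples of each of the orders
$1,\frac32,2,\ldots$ among the ratios of solutions of $w''+Pw=0$, with $P$ a
polynomial. He conjectured that no other finite order is possible. Drasin
\cite{Dra87} proved this, and Eremenko \cite{Ere93} showed that the critical
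points alone are responsible.

\begin{thmA}\label{thm:A}
If a transcendental meromorphic function $f$ of finite lower order satisfies
$\kappa(f)=0$, then $\lambda(f)=\rho(f)\in\{1,\frac32,2,\ldots\}$.
\end{thmA}

Eremenko and Zhang \cite{EZ26} have recently obtained the analogue of
Theorem~\ref{thm:A} for holomorphic curves. These results do not say how much
ramification, or how large a loss of deficiency, is forced by the remaining
orders. The \emph{deficiency problem} asks for
\[
 \Lambda(\rho)=\sup\Bigl\{\sum_a\delta(a,f):\ \rho(f)=\rho\Bigr\}.
\]
For $\rho\le1$ it was solved by Edrei \cite{Edr73}, with the help of Baernstein's
spread relation \cite{Bae73}. Shea \cite{She85} estimated $\kappa(f)$ for
functions of small order. For $\rho>1$, Miles and Shea \cite{MS73} proved the
lower bound $0.9\,|\sin\pi\rho|/(\rho+1)$ for the upper limit of
$(N(r,0)+N(r,\infty))/T(r)$. This gives the right order of magnitude in the
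deficiency problem for entire functions, and for functions with only two
deficient values; see \cite{Mil09} for later work.

For general meromorphic functions, Drasin and Weitsman \cite{DW75} constructed
examples with the deficiency sums
\[
 \Lambda_1(\rho)=2-\frac{2\sin x}{q+2\sin x},\qquad
 \Lambda_2(\rho)=2-\frac{2\cos x}{q+1},\qquad
 q=[2\rho],\quad x=\frac\pi2(2\rho-q),
\]
and proposed the following answer.

\begin{conj}[Drasin--Weitsman]\label{conj:DW}
For $\rho\ge1$ one has $\Lambda(\rho)=\max\{\Lambda_1(\rho),\Lambda_2(\rho)\}$.
\end{conj}

This is Problem~1.26 in \cite{HL19}, where no progress is reported. We know of
no earlier estimate of $2-\Lambda(\rho)$ from below that is explicit for all
$\rho>1$. Throughout the paper we write
\begin{equation}\label{eq:omega}
 d=\dist(2\rho,\Z),\qquad
 \omega(\rho)=\frac{d}{\rho\,(1+d^2\log\rho)^{1/4}}.
\end{equation}
Our main result is the following two-sided estimate.

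\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ such that the following statements hold
for every finite $\rho\ge1$.
\begin{enumerate}
\item Every transcendental meromorphic function $f$ with
$\lambda(f)\le\rho\le\rho(f)$ satisfies
\[
 \kappa(f)\ge c\,\omega(\rho).
\]
\item For any five distinct points $a_1,\ldots,a_5\in\C$ there is a meromorphic
function $f$ of order $\rho$ with
\[
 \sum_{j=1}^5\delta(a_j,f)\ge2-C\,\omega(\rho).
\]
\end{enumerate}
\end{thm}

By \eqref{eq:defect}, each part shows that the other is best possible up to the
value of the constant.

\begin{cor}\label{cor:size}
For $\rho\ge1$,
\[
 c\,\omega(\rho)\le\inf_{\rho(f)=\rho}\kappa(f)\le2-\Lambda(\rho)\le C\,\omega(\rho).
\]
\end{cor}

Since $\min\{\sin x,\cos x\}=\sin(\pi d/2)\ge d$, Conjecture~\ref{conj:DW} would
imply $2-\Lambda(\rho)\ge d/(2\rho)$. Hence we obtain

\begin{cor}\label{cor:DW}
There is an absolute constant $C_0$ such that Conjecture~\ref{conj:DW} is false
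whenever $d^2\log\rho\ge C_0$. These orders form a set of density one.
\end{cor}

For example, $2-\Lambda(\rho)\asymp\rho^{-1}(\log\rho)^{-1/4}$ when
$\rho=n+\frac14$, $n=1,2,\ldots$. We do not find the exact value of
$\Lambda(\rho)$. Our constant $C_0$ is very large, and the conjecture may still
be true for small orders.

Here is an informal explanation of the exponent $1/4$. In a suitable scaling
limit the Schwarzian derivative of $f$ becomes $e^{2\rho\zeta}\phi(\zeta)$,
where $\zeta=\log z$. During one turn around the origin, $\phi$ must rotate
through an angle of size $d$, so it cannot be holomorphic. The price, in terms
of critical points, is $|\db\phi|/|\phi|^{1/2}$. In the examples of Drasin and
Weitsman, $\db\phi$ lives on one ray. It is cheaper to put it on a Cantor set on
which its own Cauchy transform $\phi$ is large. Between the scales $1$ and
$1/\rho$ there is room for about $\log\rho$ generations, and these increase
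$|\phi|$ by a factor of about $\sqrt{\log\rho}$.

The proof has three main ingredients.
\begin{enumerate}[label=(\arabic*)]
\item We use limits at P\'olya peaks, as in \cite{Ere93}, and the estimate for
differential equations with polynomial solutions that Eremenko and Zhang
\cite{EZ26} derived from the work of Karp and Purbhoo \cite{KP26}. In
\cite{EZ26} the critical points disappear in the limit. Here they do not, and
Proposition~\ref{prop:local} measures their effect.
\item The lower bound then follows from a nonlinear inequality for the Cauchy
transform, based on Melnikov's curvature identity \cite{Mel95,MV95}.
\item The examples use a variant of Garnett's Cantor set \cite{Gar70}. The growth
of Cauchy transforms like the square root of the number of generations is well
known; see \cite{Mat96}, and \cite{AE06} for an application to logarithmic
derivatives of polynomials. Deficiencies, however, require an estimate on
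\emph{every} circle. We obtain it by redistributing the mass with a Bellman
function, in the spirit of \cite{NT96}.
\end{enumerate}

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} contains two preliminary lemmas.
Section~\ref{sec:local} gives the local estimate, from which
Theorem~\ref{thm:main}(i) is deduced in Section~\ref{sec:lower}. The Cantor
measure is constructed in Section~\ref{sec:cantor}. In Section~\ref{sec:realize}
we pass from potentials to meromorphic functions, and in Section~\ref{sec:sharp}
we prove Theorem~\ref{thm:main}(ii).

\section{Analytic preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive absolute constants, and $C_\rho$ may depend on
$\rho$. The disc with center $a$ and radius $R$ is $D(a,R)$, and $D_R=D(0,R)$.
The area mean of $u$ over $D$ is $\av uD$, and its mean over $|z|=r$ is
$\mean u$. We write $z=e^\zeta$, $\zeta=t+i\theta$, and regard functions and
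measures on the punctured $z$-plane as $2\pi i$-periodic objects in the
$\zeta$-plane. The Cauchy transform is
\[
 \Ca\sigma(z)=\int\frac{\mathrm d\sigma(w)}{z-w},\qquad \db\,\Ca\sigma=\pi\sigma.
\]

\subsection{Limits at P\'olya peaks}

Let $\Pi(t_0)=\{t<t_0,\ 0\le\theta<2\pi\}$.

\begin{lem}\label{lem:peaks}
Let $f$ and $\rho$ be as in Theorem~\ref{thm:main}(i), and let
$\kappa(f)<\kappa\le1$. There are $2\pi i$-periodic meromorphic functions $F_k$
with simple poles, and numbers $s_k\to\infty$, with the following properties.
The functions $s_k^{-1}\log|F_k'|$ converge in $L^1_\loc$ to some
$v\in W^{1,1}_\loc$. The counting measures of the zeros of $F_k'$, divided by
$s_k$, converge weakly to a measure $\nu$. With $g=2\partial v$,
\begin{equation}\label{eq:peaks}
 \nu(\Pi(t))\le e\kappa\rho\,e^{\rho t},\qquad
 \int_{\Pi(t)}|g|\dA\le C_\rho e^{\rho t}\quad(t\in\R),\qquad
 \int_{\Pi(0)}|g|\dA\ge2\pi.
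\end{equation}
\end{lem}
\begin{proof}
For almost every $a$ one has $N(r,a)\sim T(r)$. After a fractional linear change
of $f$ we may therefore assume that $N(r,f)\sim T(r)$, that all poles are simple,
and that $f(0)\ne\infty$. Then $N_1(r,f)=N(r,1/f')$. Take P\'olya peaks $r_k$ of
order $\rho$ \cite{DS72}, and put $s_k=T(r_k)$. Thus
$\limsup_kT(xr_k)/s_k\le x^\rho$ for every $x>0$, and $\log r_k=o(s_k)$.

The lemma on the logarithmic derivative gives
$T(xr_k,f')\le2T(xr_k,f)+o(s_k)$. Hence the functions
$v_k(z)=s_k^{-1}\log|f'(r_kz)|$ satisfy
$\limsup_k\int_{D_x}|v_k|\dA\le Cx^{\rho+2}$. We have
$\Delta v_k=2\pi(\nu_k-2\mu_k)$, where $\nu_k$ and $\mu_k$ are the normalized
counting measures of the critical points and the poles. Use the inequality
$n(r)\le\rho N(e^{1/\rho}r)$ and pass to a subsequence. Then $\nu_k\to\nu$ and
$\mu_k\to\mu$ weakly, $v_k\to v$ in $L^1_\loc$, and
\[
 \nu(D_x)\le e\kappa\rho x^\rho,\qquad \mu(D_x)\le e\rho x^\rho.
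\]
The Riesz decomposition in $D_{2x}$ gives
$\int_{D_x}|\nabla v|\dA\le C_\rho x^{\rho+1}$. In the variable $\zeta$, with
$F_k(\zeta)=f(r_ke^\zeta)$, these are the first two inequalities in
\eqref{eq:peaks}.

Next, $\int\log^+(1/|z|)\dd\nu\le\kappa$, while
\[
 \int\log^+\frac1{|z|}\dd\mu\ge
 \liminf_{k\to\infty}\frac{N(r_k,f)-N(xr_k,f)}{s_k}\ge1-x^\rho,\qquad 0<x<1.
\]
Letting $x\to0$ and using Jensen's formula, we obtain
$\frac1{2\pi}\int_{\Pi(0)}\partial_tv\dA\le\kappa-2\le-1$. This proves the third
inequality.
\end{proof}

\subsection{The Cauchy transform}

The next lemma is a standard consequence of the curvature method
\cite{Mel95,MV95,Mat96}. We give the short proof.

\begin{lem}\label{lem:cauchy}
Let $\sigma\ge0$ be a measure with compact support and bounded density, and let
$\sigma'$ be a complex measure with $|\sigma'|\le\sigma$. Then
\[
 \int|\Ca\sigma'|^2\dd\sigma\le
 C\int_0^\infty\!\!\int\sigma(D(z,r))^2\dd\sigma(z)\,\frac{\mathrm dr}{r^3}.
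\]
\end{lem}
\begin{proof}
Splitting $\sigma'$ into four parts, we may assume that $0\le\sigma'\le\sigma$.
If $R$ is the circumradius of $z_1,z_2,z_3$, Melnikov's identity states that
\[
 \sum_{(i,j,k)}\frac1{(z_i-z_j)\overline{(z_i-z_k)}}=\frac1{R^2},
\]
the sum being over the six permutations. Let $I$ be the integral of $R^{-2}$
against $\sigma^3$. Integrating the identity against $\sigma^3$ and
$(\sigma')^3$ gives $\int|\Ca\sigma|^2\dd\sigma=I/6$ and
$\int|\Ca\sigma'|^2\dd\sigma'\le I/6$. Integrating it against
$\sigma'\times\sigma'\times\sigma$ gives
\[
 2\int|\Ca\sigma'|^2\dd\sigma
 \le I+4\int|\Ca\sigma'|\,|\Ca\sigma|\dd\sigma'\le\tfrac53I.
\]
Finally, $R^{-2}\le4\varrho^{-2}=8\int_\varrho^\infty r^{-3}\dd r$, where
$\varrho=\max\{|z_1-z_2|,|z_1-z_3|\}$.
\end{proof}

\section{Local approximation by holomorphic functions}\label{sec:local}

Without critical points, the function $g^2$ of Lemma~\ref{lem:peaks} would be
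holomorphic. In this section we bound its distance from the holomorphic functions.

\subsection{Equations with polynomial solutions}

We need the second-order case of a result of Eremenko and Zhang. It is a
consequence of the formula of Karp and Purbhoo \cite[Theorem~1.3]{KP26}, which is
related to the Bethe algebra correspondence of \cite{MTV13}.

\begin{lem}[{\cite[Proposition~3.5]{EZ26}}]\label{lem:KP}
Let two linearly independent polynomials satisfy $y''+b_1y'+b_2y=0$, and let
$z_1,\ldots,z_m$ be the zeros of their Wronskian, with multiplicity. Then there
are constants $\gamma_{ij}$ such that
\[
 b_2(z)=\sum_{i<j}\frac{\gamma_{ij}}{(z-z_i)(z-z_j)},\qquad|\gamma_{ij}|\le2.
\]
\end{lem}

\subsection{The local estimate}

Steps~2 and~3 of the next proof adapt the argument of
\cite[Proposition~4.1]{EZ26}.

\begin{prop}\label{prop:local}
Let $F_k$ be meromorphic in $D_8$ with simple poles, and let $s_k\to\infty$.
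Suppose that $s_k^{-1}\log|F_k'|\to v$ in $L^1(D_8)$, and that the counting
measures of the zeros of $F_k'$, divided by $s_k$, converge weakly to $\nu$. Put
\[
 g=2\partial v,\qquad m=\nu(D_8),\qquad A=m+\int_{D_8}|g|\dA,
\]
and assume that $A<\infty$. Then there is a holomorphic function $h$ in $D_1$ with
\begin{equation}\label{eq:local}
 \int_{D_1}|g^2-h|^{1/2}\dA\le C\sqrt{Am}.
\end{equation}
\end{prop}
\begin{proof}
The case $A=0$ is trivial. Replacing $s_k$ by $As_k$, we may assume that $A=1$.
Multiplying the $F_k$ by constants, we may assume that $v$ has mean zero, so that
$\|v\|_{L^1(D_8)}\le C$ by Poincar\'e's inequality. We omit the index $k$ where
possible and take $k$ large.

\step{Step 1. A normalized pair of solutions.}
Let $P$ and $Q$ be the monic polynomials whose zeros are the critical points and
the poles of $F$ in $D_6$. The numbers $m_k=\deg P/s$ satisfy
$\limsup m_k\le m\le1$. Testing $\Delta\log|F'|$ against a cutoff function shows
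that $\deg Q\le Cs$. Write $F'=PQ^{-2}e^H$ in $D_6$. The harmonic function
$\Ree H$ has $L^1$ norm at most $Cs$. Hence $|\Ree H|\le Cs$ in $D_5$, and
$|H'|+|H''|\le Cs$ in $D_4$.

It follows that $g_k=F''/(sF')$ is bounded by $C$ in $L^{3/2}(D_1)$. Moreover,
$g_k\to g$ in $L^1(D_1)$. Indeed, the convergence holds in the sense of
distributions, and Cauchy transforms of measures of bounded mass in $D_6$ form a
precompact set in $L^1(D_1)$.

Since $\int_\R\log^+(1/|x|)\dd x=2$, there is a circle centered at $0$, with radius
in $(4,5)$, on which $|Q|\ge e^{-2\deg Q}$. On this circle $|F'|\le e^{Cs}$. Let
$F_0$ be one of the values of $F$ on it, and put
\[
 y_0=Qe^{-H/2},\qquad y_1=(F-F_0)y_0.
\]
These functions are holomorphic, and their Wronskian is $P$. By the maximum
principle they are bounded by $e^{Cs}$ in $D_4$. They satisfy
$y''+b_1y'+b_2y=0$ with $b_1=-P'/P$ and $b_2=(y_0'y_1''-y_0''y_1')/P$. Since
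$F''/F'=-b_1-2y_0'/y_0$, the equation for $y_0$ gives
\begin{equation}\label{eq:riccati}
 s^2g_k^2=b_1^2-4b_2-4(y_0'/y_0)'.
\end{equation}
Here $\int_{D_1}|b_1|\dA\le Cm_ks$. Also
$(y_0'/y_0)'=-H''/2-\sum_{Q(p)=0}(z-p)^{-2}$, so
\[
 \int_{D_1}\bigl|s^{-2}(y_0'/y_0)'\bigr|^{2/3}\dA\le Cs^{-1/3}\longrightarrow0.
\]

\step{Step 2. Replacement by polynomials.}
Fix a large absolute constant $K$. Taylor polynomials $\tilde y_0,\tilde y_1$ of
degree at most $Cs$ approximate $y_0,y_1$ and their first two derivatives within
$e^{-Ks}$ in $D_3$. Let $\tilde P$ be their Wronskian, and let $\tilde b_2$ be the
corresponding coefficient. There is a circle centered at $0$, with radius in
$(2,3)$, on which $|P|\ge e^{-3s}$. By Rouch\'e's theorem, $\tilde P\not\equiv0$
has at most $m_ks$ zeros in $D_2$. Its total number of zeros is at most $Cs$.

Let $E=\{z\in D_1:|P|<e^{-s}\}$. The $L^2$ norm of $\log^+(1/|P|)$ is at most
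$Cm_ks$, so the area of $E$ is at most $Cm_k^2$. If $K$ is large enough, the
formula for $b_2$ gives $|b_2-\tilde b_2|\le1$ in $D_1\setminus E$.

\step{Step 3. The holomorphic part.}
Apply Lemma~\ref{lem:KP} to $\tilde b_2$. Let $B$ be the sum of the terms in which
both zeros lie outside $D_2$. Then $h_k=-4B/s^2$ is holomorphic and bounded by $C$
in $D_{3/2}$. Let $U(z)$ be the sum of $|z-z_i|^{-1}$ over all zeros of $\tilde P$,
and let $U_0(z)$ be the sum over the zeros in $D_2$. Then
$|\tilde b_2-B|\le2U_0U$, whence
\[
 \int_{D_1}|\tilde b_2-B|^{1/2}\dA
 \le C\Bigl(\int_{D_1}U_0\dA\int_{D_1}U\dA\Bigr)^{1/2}\le Cs\sqrt{m_k}.
\]
By H\"older's inequality, $\int_E(|g_k|+|h_k|^{1/2})\dA\le Cm_k^{2/3}$. Combining
these estimates with \eqref{eq:riccati}, we obtain
\[
 \int_{D_1}|g_k^2-h_k|^{1/2}\dA\le C\sqrt m+o(1).
\]
Montel's theorem and Fatou's lemma now give \eqref{eq:local}.
\end{proof}

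\section{The lower bound for ramification}\label{sec:lower}

We prove Theorem~\ref{thm:main}(i). We may assume that $d>0$ and $\kappa(f)<1$.
Fix $\kappa\in(\kappa(f),1]$, take $g$ and $\nu$ from Lemma~\ref{lem:peaks}, and put
$\tau=\kappa\rho$. It suffices to show that
\begin{equation}\label{eq:goal}
 \tau^2\ge c\,d^2(1+d^2\log2\rho)^{-1/2}.
\end{equation}

\step{Step 1. Discs of radius comparable to $1/\rho$.}
Let $\varepsilon=2\pi/\lceil2\pi\rho\rceil$, so that
$1/(2\rho)\le\varepsilon\le1/\rho$. The letters $p,q$ denote points of the lattice
$\varepsilon(\Z+i\Z)$ in the $\zeta$-plane. A \emph{column} consists of the lattice
points with a given real part and with $0\le\Imm p<2\pi$. Put $t_p=\Ree p$,
$D_p=D(p,16\varepsilon)$, and
\[
 m_p=e^{-\rho t_p}\nu(D_p),\qquad
 A_p=m_p+\rho e^{-\rho t_p}\int_{D_p}|g|\dA,\qquad a_p=A_pm_p.
\]
By \eqref{eq:peaks}, $A_p\le C_\rho$, and the sum of the $m_p$ over a column is at
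most $C\tau$. Hence, for a square $Q$ of side $r\in[\varepsilon,50]$,
\begin{equation}\label{eq:growth}
 \rho^{-1}\sum_{p\in Q}m_p\le C\tau r.
\end{equation}
Define $M<\infty$ by
\[
 \tau M^5=\sup_S\rho^{-1}\sum_{p\in S}A_p^5m_p,
\]
where $S$ runs over all unit squares. If $Q$ has side at most $50$, H\"older's
inequality gives
\begin{equation}\label{eq:moments}
 \rho^{-1}\sum_{p\in Q}A_p^jm_p\le C\tau M^j,\qquad1\le j\le5.
\end{equation}

\step{Step 2. A smooth substitute for $g^2$.}
Proposition~\ref{prop:local}, applied to $F_k(p+2\varepsilon z)$, gives holomorphic
functions $h_p$ in $D(p,2\varepsilon)$ such that
\begin{equation}\label{eq:hp}
 \av{|g^2-h_p|^{1/2}}{D(p,2\varepsilon)}\le C\rho e^{\rho t_p}\sqrt{a_p}.
\end{equation}
We choose them compatibly with the period $2\pi i$. Take a periodic partition of
unity $(\chi_p)$, with $\chi_p$ supported in $D(p,\varepsilon)$ and
$|\nabla\chi_p|\le C\rho$, and put
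\[
 \phi(\zeta)=\rho^{-2}e^{-2\rho\zeta}\sum_p\chi_p(\zeta)h_p(\zeta).
\]
The functions $|h_p|^{1/2}$ and $|h_p-h_q|^{1/2}$ are subharmonic. So
\eqref{eq:hp} shows that $\phi$ is bounded, and that
$|h_p-h_q|\le C\rho^2e^{2\rho t}(a_p+a_q)$ on
$D(p,\varepsilon)\cap D(q,\varepsilon)$. Since $\sum\db\chi_p=0$, it follows that
\begin{equation}\label{eq:dbar}
 |\db\phi|\le C\rho\sum_pa_p\one_{D(p,\varepsilon)}.
\end{equation}
Using \eqref{eq:hp} again, together with $m_p\le\sqrt{a_p}$, we also get
\begin{equation}\label{eq:Ap}
 A_p\le C\av{|\phi|^{1/2}}{D_p}+C\sum_{|q-p|\le17\varepsilon}\sqrt{a_q}.
\end{equation}

\step{Step 3. An integral representation.}
Let $\beta$ be the fractional part of $2\rho$. Both $\phi$ and the kernel
$k(\zeta)=e^{-\beta\zeta}/(1-e^{-\zeta})$ are multiplied by $e^{-2\pi i\beta}\ne1$
when $\zeta$ increases by $2\pi i$. A bounded entire function with this property
vanishes. Therefore
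\[
 \phi(\zeta)=\frac1\pi\int_{|\Imm(w-\zeta)|\le\pi}k(\zeta-w)\,\db\phi(w)\dA(w).
\]
The difference $k(\zeta)-1/\zeta$ is bounded in $D_1$. In the rest of the strip
$|\theta|\le\pi$ we have $|k(\zeta)|\le Ce^{-d|t|}$. By \eqref{eq:moments} and
\eqref{eq:dbar}, the integral of $|\db\phi|$ over a unit square is at most
$C\tau M$.

Fix a unit square $S$, and let $S'$ and $S''$ be the concentric squares of sides
$40$ and $42$. Put
\[
 \sigma'=\one_{S'}\,\db\phi\dA,\qquad
 \sigma=\rho\sum_{p\in S''}a_p\one_{D_p}\dA.
\]
Then $|\sigma'|\le C\sigma$, and the total mass of $\sigma$ is at most $C\tau M$.
At all points within distance $16$ of $S$,
\begin{equation}\label{eq:repr}
 |\phi|\le|\Ca\sigma'|+C\tau M/d.
\end{equation}

\step{Step 4. An estimate of $M$.}
For $r\ge\varepsilon$, divide the plane into squares $Q$ of side $r$. H\"older's
inequality, \eqref{eq:growth} and \eqref{eq:moments} give
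\begin{align*}
 \int\sigma(D(z,r))^2\dd\sigma
 &\le C\sum_Q\Bigl(\rho^{-1}\!\!\sum_{p\in Q\cap S''}\!\!A_pm_p\Bigr)^3\\
 &\le C\tau^2\min\{r,1\}^2\,\rho^{-1}\sum_{p\in S''}A_p^3m_p
 \le C\tau^3M^3\min\{r,1\}^2.
\end{align*}
For $r<\varepsilon$ we have
$\sigma(D(z,r))\le C(r/\varepsilon)^2\sigma(D(z,2\varepsilon))$. Hence
Lemma~\ref{lem:cauchy} yields
\[
 \int|\Ca\sigma'|^2\dd\sigma\le C\tau^3M^3\log2\rho.
\]
Raise \eqref{eq:Ap} to the fourth power, multiply by $a_p/\rho$, and sum over
$p\in S$. Using \eqref{eq:repr} and $m_q\le C\tau$, we obtain
\begin{align*}
 \rho^{-1}\sum_{p\in S}A_p^5m_p
 &\le C\int|\Ca\sigma'|^2\dd\sigma+C(\tau M/d)^2\tau M
       +C\rho^{-1}\sum_{q\in S''}a_q^3\\
 &\le C\tau^3M^3(\log2\rho+d^{-2}).
\end{align*}
Taking the supremum over $S$ gives
\begin{equation}\label{eq:M}
 M\le C\tau(\log2\rho+d^{-2})^{1/2}.
\end{equation}

\step{Step 5. Conclusion.}
Let $I\subset S$ be a vertical segment of length one with real part $t$. By the
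Cauchy--Schwarz inequality, \eqref{eq:moments}, and the bound for the sums of $m_p$
over columns,
\[
 \int_I|\Ca\sigma'|\dd\theta
 \le\frac C\rho\sum_{p\in S''}A_pm_p\log\frac{100}{|t-t_p|+\varepsilon}\le C\tau M.
\]
Thus \eqref{eq:repr} gives $\int_0^{2\pi}|\phi|^{1/2}\dd\theta\le C(\tau M/d)^{1/2}$
for every $t$. Now sum \eqref{eq:Ap} over a column, which has at most $C\rho$ points,
and apply the Cauchy--Schwarz inequality and \eqref{eq:moments} to the last term.
We find that $\rho^{-1}\sum A_p\le C(\tau M/d)^{1/2}$ for every column. The last
inequality in \eqref{eq:peaks} now gives
\[
 2\pi\le\sum_{t_p\le0,\ 0\le\Imm p<2\pi}\rho^{-1}e^{\rho t_p}A_p
 \le C(\tau M/d)^{1/2}.
\]
Together with \eqref{eq:M}, this proves \eqref{eq:goal} and
Theorem~\ref{thm:main}(i).\qed

\section{A measure whose Cauchy transform is large on its support}\label{sec:cantor}

The function constructed in this section changes by an amount of size $\sqrt n$
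across a horizontal strip. Nevertheless, the integral of $|\db\sqrt\phi|$ along
every vertical line stays bounded. Here $z=x+iy$.

\begin{prop}\label{prop:cantor}
There are absolute constants $b,c_0,C$ such that, for every integer $n\ge1$ and every
$\xi_0\in\C$, there is a Lipschitz function $\phi\colon\C\to\C$ of period $b$ with
the following properties.
\begin{enumerate}
\item The function $\phi$ is holomorphic outside a family of disjoint closed discs in
the strip $|y|\le1/2$, with $b^{2n}$ discs in each period. Off the boundary circles it
is smooth, and $\phi-\xi_0$ and its first two derivatives are bounded by $C^n$.
\item For $\pm y\ge1$, the function $\phi-(\xi_0\mp ic_0\sqrt n)$ and its first two
derivatives are bounded by $C\sqrt n\,e^{-2\pi|y|/b}$.
\item For every $x\in\R$ and $\eta>0$,
\begin{equation}\label{eq:cost}
 \int_\R\frac{|\db\phi(x+iy)|}{|\phi(x+iy)|^{1/2}}\dd y\le C,\qquad
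 \int_{\{y:\,|\phi|\le\eta\}}|\nabla\phi(x+iy)|\dd y\le C^n\eta.
\end{equation}
\end{enumerate}
\end{prop}

The construction involves a large odd integer $b$ and a large number $J$. Until they
are fixed, at the end of Section~\ref{sec:weights}, all constants are independent of
them.

\subsection{The Cantor set}

Put $L=b^2$ and
\[
 \Gamma=\{(p+iq)(b+i)/b^2:\ p,q\in\Z,\ |p|,|q|<b/2\}.
\]
This set has $L$ points, and $i\Gamma=\Gamma$. The real parts $(bp-q)/L$ of its points
are the midpoints of the $L$ equal subintervals of $[-\frac12,\frac12]$, and so are
the imaginary parts. Since $\Gamma$ lies in a square lattice of mesh greater than $1/b$,
\begin{equation}\label{eq:lattice}
 \frac1L\sum_{\gamma'\ne\gamma}\frac1{|\gamma-\gamma'|}\le C,\qquad
 \frac1L\sum_{\gamma'\ne\gamma}\frac1{|\gamma-\gamma'|^2}\le C\log b.
\end{equation}
Let $\E$ denote the mean over $\gamma\in\Gamma$, and put
\[
 X_\gamma=\frac1L\sum_{\gamma'\ne\gamma}\frac1{\gamma-\gamma'},\qquad
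 \varsigma=\E|X|^2.
\]
We have $|X_\gamma|\le C$, and symmetrization gives $\E[\gamma X]=\frac12(1-1/L)$.
Hence $c\le\varsigma\le C$. Also $X_{i\gamma}=-iX_\gamma$. Identifying $\C$ with
$\R^2$, we conclude that
\begin{equation}\label{eq:isotropy}
 \E X=0,\qquad\E[(u\cdot X)X]=\tfrac12\varsigma u\quad(u\in\R^2).
\end{equation}

The squares of generation $0$ are the translates of $[-\frac12,\frac12]^2$ by $b\Z$.
A square $Q$ with center $z_Q$ and side $\ell$ has $L$ children $Q_\gamma$, with centers
$z_Q+\ell\gamma$ and side $\ell/L$. The projections on the real axis of the squares of
one generation have disjoint interiors. Inscribe a disc in each square of generation
$n$, and let $\sigma$ be the measure that is uniform on these discs and gives each of
them the mass $L^{-n}$. Then $\sigma(Q)$ is the side of $Q$, for every square $Q$ of
generation at most $n$.

For distinct squares $Q,Q'$ of generation $j$, let $k(Q,Q')$ be the number of
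generations back to their last common ancestor. If there is none, put $k(Q,Q')=j$. With
$\ell=L^{-j}$, we have
\begin{equation}\label{eq:far}
 \sum_{Q'\ne Q}3^{k(Q,Q')}\frac{\ell^2}{\dist(Q,Q')^2}\le\frac Cb.
\end{equation}
Indeed, by \eqref{eq:lattice}, the squares whose last common ancestor with $Q$ is $k$
generations back contribute at most $C(3/L)^k\log b$. The squares with no common
ancestor contribute at most $C/b^2$.

Cauchy transforms of $b$-periodic measures are summed symmetrically over the periods,
so their kernel is $(\pi/b)\cot(\pi z/b)$.

\subsection{A Bellman function}

For $s>0$ and $\xi\in\C$, put
\[
 R=\sqrt{s^2+|\xi|^2},\qquad P=R-\tfrac56s,\qquad M(s,\xi)=a\sqrt P,
 \qquad\text{where }\ \frac{\varsigma a^2}4=\frac23.
\]
Then $c\le a\le C$ and $R/6\le P\le R$. The derivatives of $M$ of order $k\le3$ are
$O(R^{1/2-k})$. Below, $\nabla$ and $\Delta$ act in the variable $\xi$.

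\begin{lem}\label{lem:bellman}
There is an absolute constant $c_*\in(0,1)$ such that, for $1-c_*\le r\le1$,
\[
 -P_s+\tfrac23r^2\bigl(P\Delta P-\tfrac32|\nabla P|^2\bigr)\ge c_*.
\]
\end{lem}
\begin{proof}
Put $u=s/R\in[0,1]$. Then $P_s=u-\frac56$, $|\nabla P|^2=1-u^2$, and
$P\Delta P=(1-\frac56u)(1+u^2)$. For $r=1$ the left side equals
\[
 \tfrac1{18}\bigl(10(1-u)^3+2u-1\bigr).
\]
This is positive for $u\ge\frac12$, and also for $u\le\frac12$, where
$10(1-u)^3\ge\frac54$. The lemma follows by compactness.
\end{proof}

\subsection{Choice of the densities}\label{sec:weights}

We assign a density $m_Q>0$ to each square, periodically, one generation at a time.
When generation $j$ has been treated, we put
\[
 \mu_j=\sum_Qm_Q\,\sigma|_Q,\qquad\phi_j=\xi_0+\Ca\mu_j,\qquad
 \xi_Q=\frac1{\sigma(Q)}\int_Q\phi_j\dd\sigma,\qquad M_Q=M(J+n-j,\xi_Q),
\]
where $Q$ runs over the squares of generation $j$. Note that $M_Q\ge c\sqrt J$.

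\begin{lem}\label{lem:weights}
There is an absolute constant $C_1$ such that, if $b$ and $J$ are large enough, the
densities can be chosen as follows. In generation $0$, $m_Q=a\sqrt{n/6}$. In all
generations,
\begin{equation}\label{eq:inv1}
 m_Q\le M_Q.
\end{equation}
In the generations $j<n$,
\begin{equation}\label{eq:inv2}
 \E\,m_{Q_\gamma}=m_Q,\qquad|m_{Q_\gamma}-m_Q|\le C_1m_Q/M_Q.
\end{equation}
\end{lem}
\begin{proof}
Inequality \eqref{eq:inv1} holds in generation $0$, because $P\ge s/6$. Suppose that
the densities have been chosen up to generation $j$.

\step{Step 1. The influence of the other squares.}
For large $J$, \eqref{eq:inv2} implies $|m_{Q_\gamma}-m_Q|\le m_Q/2$. Hence
$m_{Q'}\le3^{k(Q,Q')}m_Q$ for squares of generation $j$. Write
$\phi_j=m_Q\,\Ca(\sigma|_Q)+\phi^Q$. The function $\phi^Q$ is holomorphic on $Q$, and
\eqref{eq:far} gives
\begin{equation}\label{eq:external}
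 |(\phi^Q)'|\le\frac{Cm_Q}{b\ell}\quad\text{on }Q,\qquad\ell=L^{-j}.
\end{equation}

Now let $j<n$. Let $\mathcal K$ be the compact convex set of all periodic choices of the
increments $e_\gamma=m_{Q_\gamma}-m_Q$, for all $Q$ of generation $j$ at once, that
satisfy \eqref{eq:inv2}. By \eqref{eq:inv1}, $|e_\gamma|\le C_1$. For any such choice we
claim that
\begin{equation}\label{eq:increment}
 W_\gamma:=\xi_{Q_\gamma}-\xi_Q=m_Q(X_\gamma+Y_\gamma)+Z_\gamma,
\end{equation}
where
\begin{equation}\label{eq:YZ}
 \E Y=0,\qquad|Y_\gamma|\le\frac Cb,\qquad
 Z_\gamma=\frac1L\sum_{\gamma'\ne\gamma}\frac{e_{\gamma'}}{\gamma-\gamma'}
          +O\Bigl(\frac{C_1}b\Bigr).
\end{equation}

Here $m_Q(X_\gamma+Y_\gamma)$ is defined as the $\sigma$-mean of $\phi_j$ over $Q_\gamma$
minus its $\sigma$-mean over $Q$, so that $\E Y=0$. The Cauchy kernel is odd, so the
transform of $\sigma|_{Q_\gamma}$ has $\sigma$-mean zero over $Q_\gamma$. The same is true
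for $Q$. The transform of $\sigma|_{Q_{\gamma'}}$, $\gamma'\ne\gamma$, equals
\[
 \frac1{L(\gamma-\gamma')}+O\Bigl(\frac1{L^2|\gamma-\gamma'|^2}\Bigr)\quad\text{on }Q_\gamma.
\]
Together with \eqref{eq:lattice} and \eqref{eq:external}, this gives the bound for $Y$.

The term $Z_\gamma$ is the $\sigma$-mean of $\Ca(\mu_{j+1}-\mu_j)$ over $Q_\gamma$. The
children of $Q$ are treated as before. Any other square $Q'$ of generation $j$ carries a
part of $\mu_{j+1}-\mu_j$ of total mass zero and of variation at most $C_1\ell$. Its
transform on $Q$ is $O(C_1\ell^2/\dist(Q,Q')^2)$, and \eqref{eq:far} applies. This proves
\eqref{eq:YZ}. In particular,
\begin{equation}\label{eq:drift}
 |Z_\gamma|\le CC_1,\qquad\E W=\E Z=-\E[eX]+O(C_1/b).
\end{equation}

\step{Step 2. A fixed point.}
Put $s=J+n-j$. The quantities $R,P,M$ and their derivatives will be evaluated at
$(s,\xi_Q)$, so $M=M_Q$. Let
\[
 M_\gamma=M(s-1,\xi_Q+W_\gamma),\qquad\overline M=\E M_\gamma.
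\]
If $J$ is large in terms of $C_1$, then $|W_\gamma|\le CM$ with $C$ independent of $C_1$.
Hence $|M_\gamma-M|\le C_2$, where $C_2$ is also independent of $C_1$. Take $C_1=4C_2$.
For large $J$, the formula
\[
 \tilde e_\gamma=m_Q(M_\gamma-\overline M)/\overline M
\]
then defines a continuous map of $\mathcal K$ into itself. We choose the increments to be
a fixed point of this map, which exists by Brouwer's theorem. Then \eqref{eq:inv2} holds,
and $m_{Q_\gamma}=m_QM_\gamma/\overline M$. Since $M_\gamma=M_{Q_\gamma}$, it remains to
prove that
\begin{equation}\label{eq:need}
 \overline M\ge m_Q.
\end{equation}

\step{Step 3. Verification of \eqref{eq:need}.}
Put $r=m_Q/M\le1$ and $\epsilon=b^{-1}+J^{-1/2}$. If $r\le1-c_*$, then
$\overline M\ge M-C_2\ge m_Q$ for large $J$. Suppose that $r\ge1-c_*$. By Taylor's formula
and \eqref{eq:increment},
$M_\gamma=M+m_Q\nabla M\cdot X_\gamma+O(\epsilon)$. The fixed point equation therefore gives
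\[
 e_\gamma=r^2M\,\nabla M\cdot X_\gamma+O(\epsilon).
\]
By \eqref{eq:isotropy} and \eqref{eq:drift},
\[
 \E W=-\tfrac12\varsigma r^2M\,\nabla M+O(\epsilon).
\]
We now expand to second order, and use \eqref{eq:isotropy} once more:
\begin{align*}
 \overline M-M
 &=-M_s+\nabla M\cdot\E W+\tfrac12\E\bigl[\nabla^2M(W,W)\bigr]+O(R^{-1})\\
 &=-M_s+\tfrac14\varsigma r^2\bigl(M^2\Delta M-2M|\nabla M|^2\bigr)+O(\epsilon R^{-1/2})\\
 &=\frac a{2\sqrt P}\Bigl(-P_s+\tfrac23r^2\bigl(P\Delta P-\tfrac32|\nabla P|^2\bigr)
        +O(\epsilon)\Bigr).
\end{align*}
By Lemma~\ref{lem:bellman}, this is positive when $b$ and $J$ are large. Thus
$\overline M\ge M\ge m_Q$.
\end{proof}

We now fix $b$ and $J$. From here on they are absolute constants.

\subsection{Proof of Proposition~\ref{prop:cantor}}

Take $\phi=\phi_n$, and put $\ell=L^{-n}$. Outside the discs,
\begin{equation}\label{eq:cot}
 \phi(z)=\xi_0+\frac\pi b\sum_Qm_Q\ell\cot\frac{\pi(z-z_Q)}b,
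\end{equation}
where $Q$ runs over the squares of generation $n$ in one period. On the disc inscribed in $Q$,
\begin{equation}\label{eq:inside}
 \phi(z)=\phi^Q(z)+\frac{4m_Q}\ell\,\overline{(z-z_Q)}.
\end{equation}
The total mass in one period is $a\sqrt{n/6}$, and $m_Q\le Cn$ by \eqref{eq:inv2}.
Properties (i) and (ii) follow, with $c_0=\pi a/(b\sqrt6)$.

A vertical line meets the interior of at most one disc. On this disc, \eqref{eq:inside}
and the bound \eqref{eq:external} for $j=n$ give
\begin{equation}\label{eq:chord}
 |\phi-\xi_Q|\le3m_Q,\qquad|\db\phi|=\frac{4m_Q}\ell,\qquad
 -\partial_y\Imm\phi\ge\frac{3m_Q}\ell,\qquad|\nabla\phi|\le\frac{Cm_Q}\ell.
\end{equation}
By \eqref{eq:inv1}, $m_Q\le a(J+|\xi_Q|)^{1/2}$. If $|\xi_Q|\ge\max\{6m_Q,J\}$, then
$|\phi|\ge|\xi_Q|/2$ on the disc, and the first integral in \eqref{eq:cost} is at most $8a$.
Otherwise $m_Q^2\le a^2(2J+6m_Q)$, so $m_Q\le C$. In this case we take $u=\Imm\phi$ as the
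variable of integration. By \eqref{eq:chord}, the integral is at most
$\frac43\int|u|^{-1/2}\dd u$, taken over an interval of length $6m_Q$. It is therefore bounded.

The same substitution shows that the chord of the disc contributes at most $C\eta$ to the
second integral in \eqref{eq:cost}. On the rest of the line, $|\nabla\phi|\le C|\partial_y\phi|$.
By \eqref{eq:cot}, $\Ree\phi$ and $\Imm\phi$ are there rational functions of $e^{2\pi y/b}$ of
degree at most $2L^n$. Each of them is either constant or takes every value at most $2L^n$
times. Hence their variation over the set $|\phi|\le\eta$ is at most $4L^n\eta$.\qed

\section{From potentials to meromorphic functions}\label{sec:realize}

For entire functions, the equivalence of deficiency problems with problems of potential theory
is explained in \cite{Ere92}. We need a version for meromorphic functions. We obtain it from
H\"ormander's $L^2$ method \cite{Hor65}, applied to vector functions.

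\begin{prop}\label{prop:realize}
Let $\rho\ge1$ and $0\le\epsilon\le\rho$. Let $u_1,\ldots,u_5\ge0$ be $2\pi i$-periodic locally
Lipschitz functions of $\zeta$ with $|\nabla u_j|\le C_\rho e^{\rho t}$, and let $\nu\ge0$ be a
periodic measure. Put $w=\sum u_j$, and assume the following.
\begin{enumerate}
\item There is $\delta>0$ such that every disc of radius $\delta$ has two indices $i\ne k$ for
which, on this disc,
\[
 u_j=0\quad(j\ne i,k),\qquad u_iu_k=0,\qquad|\Delta(u_i-u_k)|\le\nu.
\]
\item For all $t_0$, the mass of $\nu$ in one period of the strip $t_0\le t\le t_0+1/\rho$ is at
most $\epsilon e^{\rho t_0}$.
\item $\frac12r^\rho\le\mean w\le r^\rho$ for all $r$.
\end{enumerate}
Then, for any distinct $a_1,\ldots,a_5\in\C$, there is a meromorphic function $f$ of order $\rho$
such that
\begin{equation}\label{eq:realize}
 \delta(a_j,f)\ge2\liminf_{r\to\infty}\frac{\mean{u_j}}{\mean w}-\frac\epsilon\rho,
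 \qquad1\le j\le5.
\end{equation}
\end{prop}
\begin{proof}
\step{Step 1. A norm on $\C^2$.}
Multiply the $u_j$ by a smooth function of $t$ that equals $0$ for $t\le0$ and $1$ for $t\ge1$.
Condition (i) persists if we delete $\nu$ in $t<0$ and add a multiple of area measure in
$0\le t\le1$. Pass to the $z$-plane. Let $V$ be a subharmonic function whose Laplacian is the
modified measure, with $V(0)=0$. It is harmonic in $D_1$. By (ii) and Jensen's formula,
\begin{equation}\label{eq:V}
 0\le\mean V\le\frac\epsilon{2\pi\rho}\,r^\rho+O(\log r).
\end{equation}
Put $p_j=\frac12(V+w)-u_j$. For $Y=(F,G)\in\C^2$ put
\[
 \ell_j(Y)=F-a_jG,\qquad\|Y\|_z^2=\sum_{j=1}^5|\ell_j(Y)|^2e^{-2p_j(z)}.
\]
On a disc as in (i), the functions $2p_i=V-(u_i-u_k)$ and $2p_k=V+(u_i-u_k)$ are subharmonic,
and $p_j\ge\max\{p_i,p_k\}$ for the other $j$. The same is true in $D_1$ for any $i\ne k$.
Every $\ell_j$ is a linear combination of $\ell_i$ and $\ell_k$. Hence on such a disc
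\begin{equation}\label{eq:split}
 \|Y\|_z^2\asymp|\ell_i(Y)|^2e^{-2p_i}+|\ell_k(Y)|^2e^{-2p_k},
\end{equation}
with constants depending only on $a_1,\ldots,a_5$.

\step{Step 2. An entire vector.}
Let $\varphi=K(1+|z|^2)^{1/4}$, so that $\Delta\varphi\ge\frac14K(1+|z|^2)^{-3/4}$. If $p$ is
subharmonic and $\psi$ is a smooth scalar function with compact support, then
\begin{equation}\label{eq:carleman}
 \int|\psi|^2\Delta\varphi\,e^{2p+\varphi}\dA\le4\int|\db\psi|^2e^{2p+\varphi}\dA.
\end{equation}
For smooth $p$ this follows by integration by parts, and in general by regularization.

Let $\|\cdot\|_z^*$ be the dual norm. By \eqref{eq:split} and \eqref{eq:carleman},
\begin{equation}\label{eq:apriori}
 \int(\|\psi\|_z^*)^2\Delta\varphi\,e^\varphi\dA\le C'\int(\|\db\psi\|_z^*)^2e^\varphi\dA
\end{equation}
for smooth functions $\psi$ with values in $(\C^2)^*$ that are supported in one of the above
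discs. The constant $C'$ does not depend on $K$. The discs have a fixed radius in the variable
$\zeta$, so there is a subordinate smooth partition $\sum\chi_\alpha^2=1$ with
$\sum|\nabla\chi_\alpha|^2\le C''(1+|z|^2)^{-1}$. Given any compactly supported $\psi$, apply
\eqref{eq:apriori} to each $\chi_\alpha\psi$ and add. For large $K$, the terms containing
$\nabla\chi_\alpha$ are absorbed by the left side. Thus \eqref{eq:apriori} holds for all
compactly supported $\psi$, with a larger constant.

Take $\chi\in C_c^\infty(D_1)$ equal to $1$ near $0$. By \eqref{eq:apriori} and the Hahn--Banach
theorem, there is a vector function $Y_0$ with
\[
 \db Y_0=z^{-2}\,\db\chi\cdot(z,1),\qquad\int\|Y_0\|_z^2e^{-\varphi}\dA<\infty.
\]
Then $Y=(F,G)=\chi\cdot(z,1)-z^2Y_0$ is entire. The function $f=F/G=z+O(z^2)$ is not constant, and
\begin{equation}\label{eq:L2}
 \int\|Y\|_z^2\,e^{-\varphi}(1+|z|)^{-4}\dA<\infty.
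\end{equation}

\step{Step 3. The characteristic and the deficiencies.}
By \eqref{eq:L2} and the concavity of the logarithm, every large interval of length one contains a
radius $r$ for which $\mean{\log\|Y\|_z}\le O(\sqrt r)$. We have $p_j\le\frac12(V+w)$ for all $j$,
and at each point some $p_j$ equals $\frac12(V-w)$. So, at these radii,
\begin{gather*}
 T(r,f)\le\tfrac12\mean{V+w}+O(\sqrt r),\qquad N(r,a_j)\le\mean{p_j}+O(\sqrt r),\\
 \mean{\min_j\log|\ell_j(Y)|}\le\tfrac12\mean{V-w}+O(\sqrt r).
\end{gather*}
Common zeros of $F$ and $G$ do not affect the first two bounds. The last bound gives
\[
 \sum_jm(r,a_j)\ge\mean{\log|Y|}-\mean{\min_j\log|\ell_j(Y)|}-O(1)
 \ge T(r,f)+\tfrac12\mean{w-V}-O(\sqrt r).
\]
The first bound shows that $f$ has finite order. The Second Fundamental Theorem therefore yields
$T(r,f)\ge\frac12\mean{w-V}-O(\sqrt r)$.

The functions $T$ and $N$ are increasing, and the means of $V$ and $u_j$ change by $o(r^\rho)$
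over intervals of length one. Hence, for all $r\to\infty$,
\[
 \tfrac12\mean{w-V}-o(r^\rho)\le T(r,f)\le\tfrac12\mean{w+V}+o(r^\rho),\qquad
 N(r,a_j)\le\mean{p_j}+o(r^\rho).
\]
By (iii) and \eqref{eq:V}, $T(r,f)\asymp r^\rho$. Finally,
\[
 1-\frac{N(r,a_j)}{T(r,f)}\ge\frac{2\mean{u_j}-2\mean V}{\mean w-\mean V}-o(1).
\]
The left side is also at least $-o(1)$, so we may replace the denominator by $\mean w$. Now (iii)
and \eqref{eq:V} give \eqref{eq:realize}.
\end{proof}

\section{Sharpness}\label{sec:sharp}

We prove Theorem~\ref{thm:main}(ii). Let $l\ge2$ be an integer nearest to $2\rho$. We call the
indices $1,\ldots,5$ \emph{colors}. In each construction we define a function $w\ge0$ and color the
set where it is positive. Then $u_j$ is defined to be $w$ on the part of color $j$, and $0$
elsewhere. Let $C_3\ge1$ be a sufficiently large absolute constant.

\subsection{The case $d^2\log\rho\le C_3$}

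Here $\omega(\rho)\asymp d/\rho$, and the examples of \cite{DW75} suffice. One can also argue as
follows. Take $w=e^{\rho t}|\cos(l\theta/2)|$, and color the $l$ strips in one period so that
neighbors have different colors. Proposition~\ref{prop:realize} applies with
$\nu=|\rho^2-l^2/4|\,w\dA$ and $\epsilon=Cd$, provided that $Cd\le\rho$. The ratios
$\mean{u_j}/\mean w$ are constant and have sum one, so $\sum\delta(a_j,f)\ge2-5Cd/\rho$. If
$Cd>\rho$, then $\omega(\rho)$ is bounded below by an absolute constant, and any function of order
$\rho$ will do.

\subsection{The case $d^2\log\rho>C_3$}

Now $\rho$ is large. Put
\[
 \epsilon_0=\sqrt d\,(\log\rho)^{-1/4},\qquad B=\rho^{1/100},\qquad\eta=\rho^{-1/5},\qquad
 \beta=\frac{2\pi(2\rho-l)}5.
\]
Then $\omega(\rho)\asymp\epsilon_0/\rho$ and $\epsilon_0\ge(\log\rho)^{-1/2}$. In particular, any
fixed negative power of $\rho$ is $O(\epsilon_0)$.

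\step{Step 1. Rotation through the angle $\beta$.}
Apply Proposition~\ref{prop:cantor} with $n=\lfloor c_1\log\rho\rfloor$, where $c_1$ is a small
absolute constant, and with $\xi_0=c_0\sqrt n\cot(\beta/2)$. The limits of $\phi$ as
$y\to\pm\infty$ are
\[
 \phi_\pm=\frac{c_0\sqrt n}{\sin(\beta/2)}\,e^{\mp i\beta/2},\qquad|\phi_\pm|\asymp\frac{\sqrt n}d.
\]
Let $\psi=\phi/\phi_-$ for $|y|\le n$. Let $\psi=1$ for $y\le-n-1$, and $\psi=e^{-i\beta}$ for
$y\ge n+1$. In the two remaining strips we interpolate with a fixed smooth cutoff. There $\psi$
differs from the limiting constant, together with two derivatives, by $O(e^{-2\pi n/b})$.

For small $c_1$, the following quantities are at most $B$: the number $n+1$, the number of circles
in one period, $|\psi|$, and the first two derivatives of $\psi$ off the circles. Moreover,
\eqref{eq:cost} gives, on every vertical line,
\begin{equation}\label{eq:psi}
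 \int\frac{|\db\psi|}{|\psi|^{1/2}}\dd y\le C\epsilon_0,\qquad
 \int_{\{|\psi|\le2\eta\}}|\nabla\psi|\dd y\le B\eta.
\end{equation}

\step{Step 2. The function $w$ and the measure $\nu$.}
Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on
$[2,\infty)$. Put
\begin{gather*}
 G=\chi(|\psi|/\eta)\sqrt\psi,\qquad\Psi(\zeta)=\psi(\sqrt\rho\,\zeta),\qquad
 \Phi=e^{2\rho\zeta}\Psi,\\
 h=\Ree\bigl(e^{\rho\zeta}G(\sqrt\rho\,\zeta)\bigr)=\chi(|\Psi|/\eta)\Ree\sqrt\Phi.
\end{gather*}
The functions $G$ and $h$ are defined locally up to sign, and they vanish near the zeros of $\psi$
and $\Psi$, respectively. So $w=|h|$ and $\nu=|\Delta h|$ are well defined in the whole
$\zeta$-plane. We claim that
\begin{equation}\label{eq:nu}
 \nu(\{t_0\le t\le t_0+1/\rho\})\le C\epsilon_0e^{\rho t_0}.
\end{equation}

For any $H$ we have $\Delta(e^{\rho\zeta}H)=e^{\rho\zeta}(4\rho\,\db H+\Delta H)$. Changing to the
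variable $x+iy=\sqrt\rho\,\zeta$, we see that the left side of \eqref{eq:nu} is at most
\[
 Ce^{\rho t_0}\Bigl(\sup_x\int|\db G|\dd y+|\Delta G|(\Sigma)\Bigr),
\]
where $\Sigma$ is a vertical strip of width $\rho^{-1/2}$. Since
\[
 |\db G|\le|\psi|^{-1/2}|\db\psi|+C\eta^{-1/2}|\nabla\psi|\one_{\{|\psi|\le2\eta\}},
\]
the first term is at most $C\epsilon_0+CB\eta^{1/2}$, by \eqref{eq:psi}. The absolutely continuous
part of $\Delta G$ has density at most $CB^2\eta^{-3/2}$ and vanishes for $|y|>B$. Its mass in
$\Sigma$ is at most $CB^3\rho^{-1/5}$. The singular part lives on the circles, with linear density
at most $CB\eta^{-1/2}$. The strip $\Sigma$ meets at most $B$ circles, each in a set of length at
most $C\rho^{-1/4}$. So the singular mass is at most $CB^2\rho^{-3/20}$. This proves \eqref{eq:nu}.

\step{Step 3. The coloring.}
Let $\Omega=\{|\Psi|>\eta/2\}$. Since $|\nabla\Psi|\le B\sqrt\rho$ and $\rho$ is large, the disc
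$D(\zeta,100/\rho)$ lies in $\Omega$ whenever $|\Psi(\zeta)|\ge\eta$. For the same reason, the local
branches of $\arg\Phi$ in $\Omega$ satisfy
\begin{equation}\label{eq:arg}
 \rho\le\partial_\theta\arg\Phi\le3\rho,\qquad|\partial_t\arg\Phi|\le\rho.
\end{equation}
Hence the set $\{\zeta\in\Omega:\Phi(\zeta)>0\}$ is locally a graph over the $t$-axis. Each of its
components is therefore a graph over an open interval. We call these components \emph{spines}.

Two spines are \emph{adjacent} if they are joined by a vertical segment in $\Omega$ along which
$\arg\Phi$ increases by $2\pi$. A spine is not adjacent to itself, because it is a graph. The
interiors of such segments meet no spine, and two of them either coincide or are disjoint.
Contracting compact arcs of the spines to points, we see that every finite part of the adjacency
graph is planar. By the five color theorem and the compactness theorem of de~Bruijn and Erd\H os
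\cite{BE51}, the spines can be colored with five colors so that adjacent spines have different colors.

If $w(\zeta)>0$, then $|\Psi(\zeta)|>\eta$, and $\Phi(\zeta)$ has an argument in $(-\pi,\pi)$. Move
vertically from $\zeta$ until this argument becomes zero. By \eqref{eq:arg}, we reach a spine within
distance $\pi/\rho$. We give $\zeta$ the color of this spine.

Let $D$ be a disc of radius $1/(10\rho)$ on which $w\not\equiv0$. By \eqref{eq:arg}, some branch of
$\arg\Phi$ maps $D$ into $(-\pi,3\pi)$. Over the projection of $D$ on the $t$-axis, the level sets
$\arg\Phi=0$ and $\arg\Phi=2\pi$ of this branch are arcs of two adjacent spines. Let $i\ne k$ be their
colors. The points of $D$ with $w>0$ have color $i$ where $\arg\Phi<\pi$, and color $k$ where
$\arg\Phi>\pi$. Thus $u_i-u_k=\pm h$ on $D$, and the other $u_j$ vanish there. This is condition (i) of
Proposition~\ref{prop:realize}. It also shows that $|\nabla u_j|\le C_\rho e^{\rho t}$.

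\step{Step 4. Closing up the period.}
Let $K=\lfloor\rho^{2/3}\rfloor$. A \emph{block} is the strip $\theta_-\le\theta\le\theta_+$, where
\[
 2\rho\theta_-=-(2K+1)\pi,\qquad2\rho\theta_+=(2K+1)\pi+\beta,
\]
with the function $w$, the measure $\nu$ and the coloring just constructed. Since $\Psi$ is constant
in each of the half-planes $\pm\theta\ge B/\sqrt\rho$, we have
$w=e^{\rho t}|\sin\rho(\theta-\theta_\pm)|$ near the two sides of the block. A \emph{plain strip} is a
strip $\theta_0\le\theta\le\theta_0+\pi/\rho$ of a single color, with
$w=e^{\rho t}\sin\rho(\theta-\theta_0)$ and $\nu=0$.

Take five vertical translates of the block, and shift the colors in the $i$th copy by $i$ modulo $5$.
Distribute $l'=l-5(2K+1)$ plain strips as evenly as possible among the five gaps of a cyclic
arrangement of these copies. The total width is
\[
 \frac{2\pi l+5\beta}{2\rho}=2\pi,
\]
so we obtain a $2\pi i$-periodic configuration. Color the plain strips in each gap cyclically, and
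change the first and the last one if necessary. We can arrange in this way that the colors on the two
sides of every junction are different, and that the number $l_j$ of plain strips of color $j$
satisfies $|5l_j-l'|\le C$. Near a junction $\theta=\theta_0$, the difference $u_i-u_k$ is the harmonic
function $\pm e^{\rho t}\sin\rho(\theta-\theta_0)$. Hence conditions (i) and (ii) of
Proposition~\ref{prop:realize} hold, with $\epsilon=C\epsilon_0$.

\step{Step 5. The deficiency sum.}
The integral of $w$ across a plain strip is $2e^{\rho t}/\rho$. Write its integral across one block as
$2e^{\rho t}x(t)/\rho$. Then $0\le x(t)\le CB\rho^{2/3}$. Because the colors were shifted cyclically,
the five blocks together contribute the same amount to each color. So, with $r=e^t$,
\[
 \mean{u_j}=\frac{r^\rho}{\pi\rho}\bigl(x(t)+l_j\bigr),\qquad
 \mean w=\frac{r^\rho}{\pi\rho}\bigl(5x(t)+l'\bigr).
\]
Since $l'=2\rho+O(\rho^{2/3})$, condition (iii) holds for large $\rho$. Moreover, for all $r$,
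\[
 \frac{\mean{u_j}}{\mean w}\ge\frac{l_j}{l'}-\frac{x(t)\,|5l_j-l'|}{(l')^2}
 \ge\frac{l_j}{l'}-CB\rho^{-4/3}.
\]
Proposition~\ref{prop:realize} now gives a meromorphic function $f$ of order $\rho$ with
\[
 \sum_{j=1}^5\delta(a_j,f)\ge2-CB\rho^{-4/3}-\frac{C\epsilon_0}\rho\ge2-C\,\omega(\rho).
\]
This completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
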